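\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\upshape{(\roman*)},ref=\roman*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Shrinking breathers for the surface diffusion flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed planar curves that shrink to a point under the surface diffusion flow at the Type~I rate, while their shape changes periodically in logarithmic time. None of their blow-up limits is a soliton. This disproves Chou's conjecture that Type~I singularities of the flow are self-similar, and shows that the flow has no monotonicity formula of Huisken's kind. Such breathers exist for every sufficiently large rotation number, and they model singularities of closed immersed hypersurfaces in every dimension. The proof reduces the motion of a tightly coiled curve to a Cauchy--Riemann type system, which has an exactly computable Hopf bifurcation.
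\end{abstract}

\maketitle

\section{Introduction}

The \emph{surface diffusion flow}, proposed by Mullins \cite{Mullins} as a model for the motion of crystal surfaces, moves a family of immersed curves $\gamma$ by
\begin{equation}\label{eq:SDF}
 \partial_t\gamma=-\nabla_s^2\kappa. \tag{SDF}
\end{equation}
Here $s$ is arclength, $\kappa:=\partial_s^2\gamma$ is the curvature vector, and $\nabla_s$ is the normal part of $\partial_s$. For closed planar curves, \eqref{eq:SDF} is the $H^{-1}$-gradient flow of the length $L$. It is also known as the curve diffusion flow.

Solutions can become singular in finite time \cite{Polden,EMS,Chou}. At a singular time $T$, the bending energy $B[\gamma]:=\frac12\int_\gamma|\kappa|^2ds$ satisfies
\begin{equation}\label{eq:lower}
 \liminf_{t\to T}\,(T-t)^{1/4}B[\gamma(t)]>0.
\end{equation}
For closed curves this goes back to Dziuk--Kuwert--Sch\"atzle \cite{DKS}; see also Chou \cite{Chou}. Miura and Rupp \cite{MR} extended it to complete curves. They also showed that, for curves of finite direction energy, \eqref{eq:lower} is the only alternative to convergence to a line. These results give a rate of blow-up, but say nothing about the shape of the singularity.

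The exponent in \eqref{eq:lower} is the one dictated by scaling. A singularity is said to be of \emph{Type~I} if it attains this rate, that is, if
\begin{equation}\label{eq:typeI}
 \limsup_{t\to T}\,(T-t)^{1/4}B[\gamma(t)]<\infty.
\end{equation}
For the curve shortening flow, Huisken's monotonicity formula \cite{Huisken} shows that Type~I singularities are modeled on shrinking solitons. Perelman's entropy \cite{Perelman} plays a similar role for the Ricci flow. No such formula has been found for \eqref{eq:SDF}, but its conclusion has been expected to hold. Wheeler \cite{Wheeler22} records this expectation as one of two open conjectures on the flow, and attributes it to Chou.

\medskip
\noindent\textbf{Chou's conjecture.} \emph{If a flow \eqref{eq:SDF} of closed planar curves has a Type~I singularity, then its parabolic rescaling about the center of mass converges to a self-similar solution.}
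\medskip

In this paper we show that the conjecture is false. It remains false if one passes to subsequences and allows arbitrary rigid motions. Our counterexamples are \emph{shrinking breathers}: each returns to a smaller copy of itself after a finite time, but takes different shapes in between. They also rule out any analogue of Huisken's formula, and they yield non-self-similar singularities of the surface diffusion flow of closed surfaces in $\R^3$.

This paper is organized as follows. Section~\ref{sec:main} states the results, relates them to earlier work and explains the method. Section~\ref{sec:prelim} sets up a two-scale form of the equation. In Section~\ref{sec:spectrum} we construct a family of shrinking solitons and locate the imaginary spectrum of the linearization. Section~\ref{sec:hopf} constructs the breathers, and Section~\ref{sec:hyper} treats hypersurfaces. Appendix~\ref{sec:app} computes the direction of the bifurcation.

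\section{Main results}\label{sec:main}

\subsection{Breathers}

We call a solution a \emph{soliton} if all of its curves are similar to each other. This includes solutions that shrink, rotate and translate at the same time. The product $LB$ is invariant under similarities, so it is constant along every closed soliton.

The shrinking lemniscate was found in \cite{EGMWW}, and Andrews and Wheeler \cite{AW} recently constructed infinitely many closed shrinking solitons of epicyclic type. For complete curves, see the translator of Ogden--Warren \cite{OW} and the rigidity theorems in \cite{RW,MR}. To our knowledge, it was not known whether the flow has any breathers other than solitons.

\begin{theorem}\label{thm:main}
For every $\eps_0>0$ there is $q_0\in\N$ with the following property. For each integer $q\geq q_0$ there exist a number $\Lambda\in(0,1)$ with
\[
 |\Lambda-e^{-\sqrt2\pi}|<\eps_0
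\]
and a smooth solution $\gamma:(-\infty,0)\times S^1\to\R^2$ to \eqref{eq:SDF} such that:
\begin{enumerate}
\item\label{it:shape} Each $\gamma(t)$ is locally convex, has rotation number $q$, is not a multiple cover, and has its center of mass at the origin.
\item\label{it:dss} Up to reparametrization, $\gamma(\Lambda^4t)=\Lambda\gamma(t)$ for all $t<0$.
\item\label{it:nonconst} Neither $L[\gamma(t)]B[\gamma(t)]$ nor $|t|^{1/4}B[\gamma(t)]$ is constant in $t$.
\end{enumerate}
The number of such solutions, counted modulo isometries and parabolic rescalings, tends to infinity as $q\to\infty$.
\end{theorem}

\begin{remark}\label{rem:mu}
The blow-up dichotomy in \cite{MR} covers the flows $\partial_t\gamma=-\nabla_s^2\kappa+\mu|\kappa|^2\kappa$ with $\mu\geq0$. Theorem~\ref{thm:main} holds for these flows as well, provided that $|\mu|$ is small depending on $\eps_0$; see the end of Section~\ref{sec:hopf}. In particular, the phenomenon does not rely on conservation of area.
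\end{remark}

\subsection{Type I singularities and monotonicity formulae}

\begin{corollary}\label{cor:chou}
Each solution in Theorem~\ref{thm:main} shrinks to the origin at $T=0$, and the singularity is of Type~I. The rescaled curves $|t|^{-1/4}\gamma(t)$ have uncountably many pairwise non-similar limits along sequences $t_j\to0$, and none of these limits generates a soliton. In particular, Chou's conjecture is false.
\end{corollary}

\begin{proof}
By \eqref{it:dss}, the rescaled curves are periodic in $\log|t|$. This gives \eqref{eq:typeI}, and shows that the limits are exactly the curves $|t_0|^{-1/4}\gamma(t_0)$ with $t_0<0$. By \eqref{it:nonconst}, the values of $LB$ on these limits fill an interval. If one of them generated a soliton, then by uniqueness $L[\gamma(t)]B[\gamma(t)]$ would be constant for $t\geq t_0$. By periodicity it would be constant for all $t$, contradicting \eqref{it:nonconst}.
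\end{proof}

By \eqref{it:nonconst}, the limit inferior in \eqref{eq:lower} need not be a limit, even at a Type~I singularity. The next corollary says that no scale-invariant monotone quantity can detect solitons.

\begin{corollary}\label{cor:mono}
Let $\mathcal W(\gamma,r)\in\R$ be defined for closed immersed planar curves $\gamma$ and $r>0$. Suppose that $\mathcal W$ is invariant under reparametrization and that $\mathcal W(c\gamma,cr)=\mathcal W(\gamma,r)$ for $c>0$. If $\mathcal W(\gamma(t),|t|^{1/4})$ is monotone in $t<0$ along every solution to \eqref{eq:SDF}, then it is constant along some solution that is not a soliton.
\end{corollary}

\begin{proof}
Along a solution from Theorem~\ref{thm:main}, this function is both monotone and periodic in $\log|t|$.
\end{proof}

\subsection{Higher dimensions}

For hypersurfaces, the surface diffusion flow has normal velocity $\Delta H$, where $H$ is the mean curvature. Work on its singularities has centered on self-similar pinch-off; see \cite{BBW,Wheeler26}. Our breathers give singularities of a different kind.

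\begin{theorem}\label{thm:hyper}
Let $m\geq2$, and let $\gamma$ be one of the breathers constructed for Theorem~\ref{thm:main}. There is a smooth surface diffusion flow $[t_0,0)\times S^1\times S^{m-1}\to\R^{m+1}$ of closed immersed hypersurfaces that collapses to a round $(m-1)$-sphere as $t\to0$, with curvature bounded by $C|t|^{-1/4}$. At each point of this sphere, the limits of the parabolic rescalings are, up to a fixed rotation, exactly the flows
\[
 t\mapsto c\,\gamma(t/c^4)\times\R^{m-1},\qquad c>0.
\]
In particular, the tangent flow is not unique, and no tangent flow is a soliton.
\end{theorem}

\begin{remark}
Our curves are closed and have many self-intersections. We therefore say nothing about Giga's conjecture that flows which remain embedded exist globally, which is the other conjecture in \cite{Wheeler22}. We also do not know whether non-self-similar Type~I singularities occur for complete curves of finite direction energy, or for small rotation numbers. No stability of the breathers is claimed.
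\end{remark}

\subsection{The method}

Consider a curve consisting of many almost circular loops, with slowly varying radius $a(t,\theta)$ and center $C(t,\theta)\in\C$, where $\theta$ is the normal angle. To leading order, \eqref{eq:SDF} becomes
\begin{equation}\label{eq:heuristic}
 a^4C_t=-2iC_\theta,\qquad a^5a_t=-2|C_\theta|^2.
\end{equation}
This system has a shrinking solution whose centers lie on a large circle, traversed in the direction opposite to the loops. It corresponds to solitons of the epicyclic type in \cite{AW}; we rederive what we need about them. A modulation of this solution with $\xi$ waves per turn of the large circle has growth rates $\lambda$ given by
\begin{equation}\label{eq:P}
 P(\lambda,\xi):=\lambda(\lambda-2)(\lambda-4)-\xi^2(\lambda+2)=0.
\end{equation}
The key observation is that
\[
 P(\lambda,\sqrt6)=(\lambda^2+2)(\lambda-6).
\]
Thus a pair of eigenvalues lies on the imaginary axis at $\xi=\sqrt6$, and this is the source of the breathers.

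Discretely self-similar blow-up is known from other contexts \cite{Choptuik,EF}. In particular, Dallaston--Fontelos--Tseluiko--Kalliadasis \cite{DFTK} observed numerically that it can arise from a self-similar profile through a Hopf bifurcation, in a family of thin-film equations. We use the same mechanism, in the functional analytic form of Crandall--Rabinowitz \cite{CR}. Three difficulties have to be overcome.

First, \eqref{eq:SDF} contains no parameter. We use the angle of a rotational symmetry as the parameter. The curve closes up only if this angle is a rational multiple of $\pi$, so we must prove that the angle actually varies along the bifurcating branch. This requires a third-order computation.

Second, \eqref{eq:heuristic} is a singular limit of \eqref{eq:SDF}, and it is not parabolic. We therefore use it only on finitely many Fourier modes, and apply the implicit function theorem to the original equation.

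Third, \eqref{eq:SDF} has resonances at short wavelengths that \eqref{eq:heuristic} does not see. We avoid them by an arithmetic choice of the number of loops per period.

\section{Preliminaries}\label{sec:prelim}

\subsection{The rescaled flow}

Let $\mathbf n(\theta):=(\cos\theta,\sin\theta)$. A function $h(\theta)$ with $\varrho:=h+h_{\theta\theta}>0$ is the support function of the locally convex curve
\[
 \gamma_h:=h\,\mathbf n+h_\theta\,\mathbf n_\theta,
\]
for which $ds=\varrho\,d\theta$ and $\kappa=-\varrho^{-1}\mathbf n$. If $h$ is $2\pi q$-periodic, then $\gamma_h$ is closed with rotation number $q$, and
\begin{equation}\label{eq:LB}
 L[\gamma_h]=\int_0^{2\pi q}\varrho\,d\theta,\qquad B[\gamma_h]=\frac12\int_0^{2\pi q}\varrho^{-1}d\theta.
\end{equation}
A family $\gamma_h$ has normal velocity $h_t\mathbf n$. Hence it solves \eqref{eq:SDF}, after reparametrization, if $h_t=\partial_s^2\varrho^{-1}=(2\varrho)^{-1}(\varrho^{-2})_{\theta\theta}$.

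Given $\eps>0$, define $\tau$ by $e^{-\tau}=(-8\eps t)^{1/4}$. Then the curves $e^{-\tau}\gamma_{h(\cdot,\tau)}$ solve \eqref{eq:SDF} if
\begin{equation}\label{eq:rescaled}
 \eps\varrho\,(h_\tau-h)-\tfrac14(\varrho^{-2})_{\theta\theta}=0.
\end{equation}
We look for solutions to \eqref{eq:rescaled} that are periodic in both variables. Let $N$ be a large integer, and let $(\omega,J)$ be real parameters close to $(\sqrt2,\sqrt6)$. Set
\begin{equation}\label{eq:parameters}
 \eps:=\frac1{NJ-1},\qquad \nu:=\eps J,\qquad\text{so that}\quad N\nu=1+\eps.
\end{equation}
We require $h$ to be $2\pi$-periodic in $y:=\nu\theta$ and in $\sigma:=\omega\tau$, and even in $y$.

Fix $\alpha\in(0,1)$. For $j=0,4$, let $\mathcal X^j$ be the space of real functions of $(y,\sigma)$ with these symmetries and of parabolic H\"older class $C^{j+\alpha,(j+\alpha)/4}$. The left hand side of \eqref{eq:rescaled} defines a real analytic map
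\[
 (h,\omega,J)\mapsto\mathcal F_N(h,\omega,J)\in\mathcal X^0
\]
on the open set of $h\in\mathcal X^4$ with $\varrho>0$. Its derivative in $h$ has principal part $\eps\omega\varrho\,\partial_\sigma+\frac12\nu^4\varrho^{-3}\partial_y^4$. By Schauder theory, this derivative is Fredholm of index zero, and zeros of $\mathcal F_N$ are smooth.

\subsection{Two scales}

Now let $h$ be a $2\pi$-periodic function of three variables $(\psi,x,\sigma)$. We call it \emph{even} if it is invariant under $(\psi,x)\mapsto(-\psi,-x)$. A dot stands for $\partial_\tau=\omega\partial_\sigma$. Define
\[
 \D:=(1+\eps)\partial_\psi+\eps J\partial_x,\qquad \varrho:=h+\D^2h,\qquad
 \mathcal F:=\eps\varrho\,(\dot h-h)-\tfrac14\D^2\varrho^{-2}.
\]
Here $\eps$ and $J$ may be regarded as independent. When they are related by \eqref{eq:parameters}, restriction to the \emph{diagonal} $(\psi,x)=(Ny,y)$ turns $\D$ into $\partial_\theta$, and $\mathcal F$ into $\mathcal F_N$.

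Write $\eps=\delta^2$. We split $h$ and $\mathcal F$ according to their Fourier modes in $\psi$:
\begin{equation}\label{eq:ansatz}
 \begin{aligned}
 h&=a+\delta^{-1}\Re(Ze^{i\psi})+\delta^2g,\\
 \mathcal F&=\delta^2G_0+\delta\Re(G_1e^{i\psi})+\delta^2G_2.
 \end{aligned}
\end{equation}
The real functions $a,G_0$ and the complex functions $Z,G_1$ depend only on $(x,\sigma)$. The real functions $g,G_2$ are orthogonal to $1$ and $e^{\pm i\psi}$ for each $(x,\sigma)$. We put
\[
 U:=(a,Z,g),\qquad \mathcal G:=(G_0,G_1,G_2),\qquad V:=Z-iJZ_x,\qquad W:=Z-\dot Z.
\]
In the variable $\psi$ we use the norm of $C^{4,\alpha}(S^1)$ for $g$, and that of $C^{0,\alpha}(S^1)$ for $G_2$.

\begin{lemma}\label{lem:limit}
At each point $(x,\sigma)$ with $a>0$, the quantity $\mathcal G$ is a real analytic function of $\delta$, $\dot U$ and $(J\partial_x)^kU$, $0\leq k\leq4$, near $\delta=0$. At $\delta=0$,
\begin{align*}
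 G_0&=a(\dot a-a)+\Re(\overline VW),\\
 G_1&=a^{-3}V-aW,\\
 G_2&=\tfrac12a^{-3}(\partial_\psi^2+\partial_\psi^4)g+\Re\big[(6a^{-4}V^2+VW)e^{2i\psi}\big].
\end{align*}
\end{lemma}

\begin{proof}
We have $\D^2=\partial_\psi^2+2\delta^2\partial_\psi(\partial_\psi+J\partial_x)+O(\delta^4)$. Hence $\varrho$ and $\eps(\dot h-h)$ are polynomials in $\delta$, with
\begin{align*}
 \varrho&=a-2\delta\Re(Ve^{i\psi})+\delta^2(g+g_{\psi\psi})+O(\delta^3),\\
 \eps(\dot h-h)&=-\delta\Re(We^{i\psi})+\delta^2(\dot a-a)+O(\delta^4).
\end{align*}
It follows that $\mathcal F$ is analytic in $\delta$, and that
\[
 \varrho^{-2}=a^{-2}+4\delta a^{-3}\Re(Ve^{i\psi})
 +\delta^2\big[12a^{-4}(\Re(Ve^{i\psi}))^2-2a^{-3}(g+g_{\psi\psi})\big]+O(\delta^3).
\]
Since $\D^2a^{-2}=O(\delta^4)$, the expansion of $\mathcal F$ has no term of order $\delta^0$. Its term of order $\delta$ is $\Re[(a^{-3}V-aW)e^{i\psi}]$. Its term of order $\delta^2$ is the sum of the stated expressions for $G_0$ and $G_2$, and contains no modes $e^{\pm i\psi}$. This proves the claim.
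\end{proof}

The equations $G_0=G_1=0$ at $\delta=0$ are the rescaled form of \eqref{eq:heuristic}, with $C=\delta^{-1}\overline Ze^{-i\eps\theta}$. They do not involve $g$.

\section{Coiled solitons and their spectrum}\label{sec:spectrum}

\subsection{The solitons}

At $\delta=0$, the equation $\mathcal G=0$ has the constant solution
\[
 a=1,\qquad Z=1,\qquad g=-\tfrac76\cos2\psi.
\]
We linearize at this solution in the real unknowns $(a,\Re Z,\operatorname{Im}Z,g)$, complexify, and replace $\partial_\tau$ by $\lambda$ and $J\partial_x$ by $i\xi$. The resulting operator is block triangular. One diagonal block is $\frac12(\partial_\psi^2+\partial_\psi^4)$, which is invertible on the space of $g$. The other is
\begin{equation}\label{eq:M}
 M(\lambda,\xi)=
 \begin{pmatrix}
 \lambda-2&2-\lambda&i\xi\\
 -4&\lambda&i\xi\\
 0&-i\xi&\lambda
 \end{pmatrix},
 \qquad \det M(\lambda,\xi)=P(\lambda,\xi),
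\end{equation}
with $P$ as in \eqref{eq:P}.

For even triples $U$ independent of $(x,\sigma)$, the number $Z$ is real. Thus only the upper left $2\times2$ block of $M(0,0)$ occurs, and its determinant is $8$. The implicit function theorem gives an analytic family $U_*(\delta)$ of even solutions to $\mathcal G=0$ that are independent of $(x,\sigma)$. For $\delta\neq0$, the corresponding function $h_*(\psi)$ is the support function of a shrinking soliton.

The functions $\eps h_*=O(\delta)$ and $\varrho_*=1+O(\delta)$ are analytic in $\delta$. By local uniqueness, replacing $\delta$ by $-\delta$ translates them by $\pi$ in $\psi$.

Let $\mathcal M(\lambda,\xi,\delta)$ denote the linearization of $\mathcal G$ at $U_*(\delta)$, with the same replacements as above. It is analytic in all variables by Lemma~\ref{lem:limit}. On the Fourier mode $e^{i(nx+l\sigma)}$, the linearization acts as $\mathcal M(il\omega,nJ,\delta)$.

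\begin{lemma}\label{lem:algebra}
The following properties hold.
\begin{enumerate}
\item\label{it:nonres} For $(n,l)\in\Z^2$, we have $P(i\sqrt2\,l,\sqrt6\,n)=0$ only if $(n,l)=(0,0)$ or $|n|=|l|=1$.
\item\label{it:trans} The map $(\omega,J)\mapsto P(i\omega,J)\in\C$ vanishes at $(\sqrt2,\sqrt6)$, and its real derivative there is invertible.
\item\label{it:kernel} The kernel of $M(i\sqrt2,\sqrt6)$ is spanned by a vector with nonzero first component.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims follow from
\begin{equation}\label{eq:Pimag}
 P(i\omega,J)=6\omega^2-2J^2+i\omega(8-\omega^2-J^2).
\end{equation}
For the third, note that the lower right $2\times2$ block of $M(i\sqrt2,\sqrt6)$ has determinant $-8\neq0$.
\end{proof}

\subsection{Short wavelengths}

The operator $\mathcal M$ is under control only for bounded $(\lambda,\xi)$. To treat all modes, we return to the unscaled variables $\zeta:=\eps\lambda$ and $\beta:=\eps\xi$. The linearization of $\mathcal F$ at $h_*$ then acts on functions of $\psi$ as
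\[
 \mathcal L(\zeta,\beta,\delta)f=(\zeta-\eps)\varrho_*f-\eps h_*(1+\D_\beta^2)f
 +\tfrac12\D_\beta^2\big(\varrho_*^{-3}(1+\D_\beta^2)f\big),
\]
where $\D_\beta:=(1+\eps)\partial_\psi+i\beta$. This operator is analytic near $\delta=0$. At $\delta=0$ it multiplies $e^{ij\psi}$ by
\begin{equation}\label{eq:symbol}
 \zeta+\tfrac12(j+\beta)^2\big((j+\beta)^2-1\big).
\end{equation}
For $\delta\neq0$, the operators $\mathcal L(\eps\lambda,\eps\xi,\delta)$ and $\mathcal M(\lambda,\xi,\delta)$ differ only by the scalings in \eqref{eq:ansatz}.

\begin{lemma}\label{lem:Delta}
There is a holomorphic function $\Delta(\zeta,\beta,\eps)$ near $0\in\C^3$, with real Taylor coefficients, such that for small $(\zeta,\beta,\delta)$ the operator $\mathcal L(\zeta,\beta,\delta)$ is injective if and only if $\Delta(\zeta,\beta,\delta^2)\neq0$. Moreover,
\begin{align}
 \Delta(\zeta,\beta,\eps)&=\zeta(\zeta-2\eps)(\zeta-4\eps)-\beta^2(\zeta+2\eps)+O\big((|\zeta|+|\beta|+|\eps|)^4\big),\label{eq:cubic}\\
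 \Delta(0,\beta,\eps)&=\beta^2\Big(\tfrac12\beta^2-2\eps+O\big((|\beta|^2+|\eps|)^2\big)\Big).\label{eq:steady}
\end{align}
\end{lemma}

\begin{proof}
Split functions of $\psi$ into the span of $1,\cos\psi,\sin\psi$ and its orthogonal complement. The block of $\mathcal L$ on the complement is invertible near $(\zeta,\beta,\delta)=0$. Let $\Delta$ be the determinant of the corresponding $3\times3$ Schur complement. It is analytic, and it vanishes precisely when $\mathcal L$ has a kernel.

Translation of $\psi$ by $\pi$ conjugates $\mathcal L(\zeta,\beta,\delta)$ to $\mathcal L(\zeta,\beta,-\delta)$, so $\Delta$ is an analytic function of $\eps=\delta^2$. The reflection $\psi\mapsto-\psi$ shows that $\Delta$ is even in $\beta$. Complex conjugation then shows that its Taylor coefficients are real.

The scalings in \eqref{eq:ansatz} give
\[
 \Delta(\eps\lambda,\eps\xi,\eps)=\eps^3\det\mathcal S(\lambda,\xi,\delta),
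\]
where $\mathcal S$ is the Schur complement of $\mathcal M$. Since $\mathcal M$ is block triangular at $\delta=0$, we have $\mathcal S(\lambda,\xi,0)=M(\lambda,\xi)$. Thus $\eps^{-3}\Delta(\eps\lambda,\eps\xi,\eps)\to P(\lambda,\xi)$ as $\eps\to0$, for all $(\lambda,\xi)$. This is \eqref{eq:cubic}.

By rotational invariance, $\partial_\psi h_*$ lies in the kernel of $\mathcal L(0,0,\delta)$ for $\delta\neq0$. Hence $\Delta(0,\beta,\eps)$ is $\beta^2$ times an analytic function of $(\beta^2,\eps)$. By \eqref{eq:cubic}, this function equals $-2\eps+O(\eps^2)$ when $\beta=0$. Multiplying \eqref{eq:symbol} over $j=0,\pm1$ gives $\Delta(0,\beta,0)=\frac12\beta^4+O(\beta^6)$. This proves \eqref{eq:steady}.
\end{proof}

The zeros of \eqref{eq:steady} near $\beta=\pm2\sqrt\eps$ are the resonances that are invisible in \eqref{eq:P}. We now choose $N$ so as to avoid them.

\begin{proposition}\label{prop:nonresonance}
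Let $(\omega_N,J_N)=(\sqrt2,\sqrt6)+O(1/N)$, and define $\eps,\nu$ by \eqref{eq:parameters} with $J=J_N$. There are infinitely many $N$ such that
\[
 \mathcal L(i\eps l\omega_N,n\nu,\sqrt\eps)
\]
is injective for all $(n,l)\in\Z^2$ with $|n|\leq N/2$, except possibly when $(n,l)=(0,0)$ or $|n|=|l|=1$.
\end{proposition}

\begin{proof}
Let $N=N_k$ be an integer nearest to $\frac{\sqrt6}4(k^2+k)$. Then
\begin{equation}\label{eq:arith}
 \min_{n\in\Z}\Big|n^2-\frac{4N_k}{\sqrt6}\Big|\to\infty\qquad\text{as }k\to\infty.
\end{equation}
Suppose that along a subsequence injectivity fails for some non-exceptional $(n,l)$. Put $\zeta:=i\eps l\omega_N$ and $\beta:=n\nu$, so that $\zeta$ is imaginary and $|\beta|\leq2/3$.

If $|\zeta|+|\beta|$ is bounded away from zero, then the modulus of \eqref{eq:symbol} is at least $c(1+|\zeta|+j^4)$ for all $j\in\Z$. On the other hand,
\[
 \|(\mathcal L(\zeta,\beta,\delta)-\mathcal L(\zeta,\beta,0))f\|_{L^2}\leq C|\delta|\big(|\zeta|\,\|f\|_{L^2}+\|f\|_{H^4}\big),
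\]
so $\mathcal L$ is injective for small $\delta$. Therefore $(\zeta,\beta)\to0$, and $\Delta(\zeta,\beta,\eps)=0$.

Suppose that $l\neq0$ along a subsequence. Since $\Delta$ has real Taylor coefficients, its imaginary part comes from the terms that are odd in $\zeta$. Dividing these by $\zeta$, we obtain from \eqref{eq:cubic} that
\[
 8\eps^2-|\zeta|^2-\beta^2=O\big((|\zeta|+|\beta|+\eps)^3\big).
\]
Thus $|\zeta|+|\beta|\leq C\eps$, and we may assume that $(n,l)$ is constant. Dividing \eqref{eq:cubic} by $\eps^3$ yields $P(i\sqrt2\,l,\sqrt6\,n)=0$, contrary to Lemma~\ref{lem:algebra}\,\eqref{it:nonres}.

Hence $l=0$ and $n\neq0$ for large $N$. Now \eqref{eq:steady} gives $\beta^2=4\eps+O(\eps^2)$, and so
\[
 n^2=\frac{4}{\eps J_N^2}+O(1)=\frac{4N}{\sqrt6}+O(1).
\]
This contradicts \eqref{eq:arith}.
\end{proof}

\section{Construction of the breathers}\label{sec:hopf}

\subsection{The branch to third order}

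Set $\eta:=N^{-1/2}$. Then \eqref{eq:parameters} reads
\[
 \delta=\eta\,(J-\eta^2)^{-1/2},
\]
which is analytic in $(\eta,J)$ near $(0,\sqrt6)$. In this subsection we treat $\eta$ as a small real parameter.

A function has \emph{degree at most $j$} if its Fourier series in $(x,\sigma)$ contains only modes $e^{i(nx+l\sigma)}$ with $|n|,|l|\leq j$. Let $\Pi$ be the projection onto functions of degree at most $3$. We call the modes with $|n|=|l|=1$ \emph{critical}. On a real even function, the mode $(1,1)$ determines the other three critical modes.

\begin{proposition}\label{prop:formal}
There are analytic functions $U_1(b,\eta)$, $\omega(b,\eta)$, $J(b,\eta)$ of small $(b,\eta)\in\R^2$ with the following properties. The triple $U_1$ is even and of degree at most $3$, and the coefficient of $e^{i(x+\sigma)}$ in its first component is $-1/4$. Moreover:
\begin{enumerate}
\item\label{it:residual} For $U:=U_*(\delta)+bU_1$ we have $\mathcal G=O(b^4)$. For $j\leq3$, the coefficient of $b^j$ in $U$ has degree at most $j$.
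\item\label{it:base} $U_1(0,\eta)$ contains only critical modes, and
\[
 (\omega,J)(0,\eta)=(\sqrt2,\sqrt6)+O(\eta^2).
\]
\item\label{it:direction} $J(b,\eta)^2=J(0,\eta)^2+c(\eta)b^2+O(b^3)$, where $c(0)=-9/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the equation
\begin{equation}\label{eq:truncated}
 b^{-1}\,\Pi\,\mathcal G\big(U_*(\delta)+bU_1\big)=0
\end{equation}
for the unknowns $(U_1,\omega,J)$, together with the stated normalization. It is analytic across $b=0$ and $\eta=0$. At $b=\eta=0$ it has a solution with $(\omega,J)=(\sqrt2,\sqrt6)$ and with $U_1$ containing only critical modes. This follows from \eqref{eq:M} and Lemma~\ref{lem:algebra}\,\eqref{it:kernel}.

We claim that the derivative in $(U_1,\omega,J)$ is invertible at this solution. The derivative splits according to Fourier modes, and the variations of $(\omega,J)$ contribute only to the critical ones. It is invertible on the mode $(0,0)$ by evenness, and on the other non-critical modes by Lemma~\ref{lem:algebra}\,\eqref{it:nonres}.

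On the mode $(1,1)$, triangularity reduces the claim to the invertibility of
\[
 \C^3\times\R^2\ni(f,\omega',J')\mapsto(Mf+M'f_0,\ f^{(1)})\in\C^3\times\C.
\]
Here $M=M(i\sqrt2,\sqrt6)$, the vector $f_0$ spans $\ker M$, the matrix $M'$ is the derivative of $M(i\omega,J)$ in the direction $(\omega',J')$, and $f^{(1)}$ is the first component of $f$. Suppose that $(f,\omega',J')$ is mapped to zero. Then $M'f_0$ lies in the range of $M$, so the derivative of $\det M$ in the direction $(\omega',J')$ vanishes. Lemma~\ref{lem:algebra}\,\eqref{it:trans} gives $\omega'=J'=0$, and Lemma~\ref{lem:algebra}\,\eqref{it:kernel} then gives $f=0$. This proves the claim, and the implicit function theorem provides an analytic solution to \eqref{eq:truncated}.

For small $\eta$, the invertibility on each mode persists. We expand \eqref{eq:truncated} in powers of $b$.

At order $b^0$ we find that $U_1(0,\eta)$ contains only critical modes. Since it is nonzero, $\Delta(i\eps\omega,\eps J,\eps)=0$ at $b=0$. By \eqref{eq:cubic} this means $P(i\omega,J)=O(\eps)$, and \eqref{it:base} follows from Lemma~\ref{lem:algebra}\,\eqref{it:trans}.

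At order $b$, the quadratic terms contain only modes with $n,l\in\{0,\pm2\}$. Hence $\partial_b\omega=\partial_bJ=0$ at $b=0$, and $\partial_bU_1(0,\eta)$ contains only these modes. Consequently the coefficient of $b^j$ in $U$, and therefore in $\mathcal G$, has degree at most $j$ for $j\leq3$. The projection $\Pi$ does not affect these coefficients, which proves \eqref{it:residual}.

It remains to evaluate $c(0)$. This involves only the explicit equations $G_0=G_1=0$ of Lemma~\ref{lem:limit}, and is done in Appendix~\ref{sec:app}.
\end{proof}

\subsection{The exact branch}

Let $\langle\cdot\rangle$ denote the average over $y$.

\begin{proposition}\label{prop:branch}
For infinitely many $N$ there is an analytic curve
\[
 b\mapsto(h_b,\omega_b,J_b)\in\mathcal X^4\times\R^2,
\]
defined for small $|b|$, of zeros of $\mathcal F_N$ with $\varrho_b>0$, such that:
\begin{enumerate}
\item\label{it:nonvertical} $(\omega_0,J_0)=(\sqrt2,\sqrt6)+O(1/N)$, and $b\mapsto J_b$ is not constant.
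\item\label{it:coefficient} The coefficient of $e^{i(y+\sigma)}$ in $h_b$ is $-b/4$.
\item\label{it:oscillate} For $b\neq0$, neither $\langle\varrho_b^{-1}\rangle$ nor $\langle\varrho_b\rangle\langle\varrho_b^{-1}\rangle$ is constant in $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:nonresonance} with $(\omega_N,J_N):=(\omega,J)(0,N^{-1/2})$. Fix a large $N$ provided by it, and let $\eta=N^{-1/2}$. From now on, constants may depend on $N$.

Consider the equation
\begin{equation}\label{eq:exact}
 b^{-1}\mathcal F_N\big(h_*(N\,\cdot)+bf,\omega,J\big)=0
\end{equation}
for $(f,\omega,J)\in\mathcal X^4\times\R^2$, together with the condition that the coefficient of $e^{i(y+\sigma)}$ in $f$ is $-1/4$. Note that $h_*$ depends on $J$ through $\delta$. The equation is analytic across $b=0$.

Let $\tilde f(b)$ be the restriction to the diagonal of the function associated with $U_1(b,\eta)$ by \eqref{eq:ansatz}. For $N\geq5$ it satisfies the normalization. By Proposition~\ref{prop:formal}\,\eqref{it:residual}, the triple $(\tilde f(b),\omega(b,\eta),J(b,\eta))$ solves \eqref{eq:exact} up to an error $O(b^3)$ in $\mathcal X^0$. In particular, it is an exact solution at $b=0$.

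The derivative of the normalized equation at this solution is a Fredholm operator of index zero from $\mathcal X^4\times\R^2$ to $\mathcal X^0\times\C$. Let $(f,\omega',J')$ lie in its kernel, and decompose
\[
 f(y,\sigma)=\sum_{-N/2<n\leq N/2}\ \sum_{l\in\Z}e^{i(ny+l\sigma)}f_{nl}(Ny)
\]
with $2\pi$-periodic functions $f_{nl}$. The variations $(\omega',J')$ contribute only to the terms with $|n|=|l|=1$. For all other $(n,l)$ we thus have
\[
 \mathcal L(i\eps l\omega_N,n\nu,\delta)f_{nl}=0.
\]
By Proposition~\ref{prop:nonresonance}, these $f_{nl}$ vanish if $(n,l)\neq(0,0)$. The function $f_{00}$ is even, so it vanishes by the nondegeneracy of $U_*$.

On the critical terms, the equation \eqref{eq:exact} at $b=0$ agrees with \eqref{eq:truncated} at $b=0$, up to the invertible substitutions \eqref{eq:ansatz}, which depend smoothly on $J$. The proof of Proposition~\ref{prop:formal} therefore shows that the critical terms of $f$ vanish, and that $\omega'=J'=0$. Hence the derivative is invertible.

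The implicit function theorem now gives an analytic solution $(f_b,\omega_b,J_b)$ to \eqref{eq:exact}, and
\begin{equation}\label{eq:close}
 (f_b,\omega_b,J_b)=\big(\tilde f(b),\omega(b,\eta),J(b,\eta)\big)+O(b^3).
\end{equation}
Put $h_b:=h_*(N\,\cdot)+bf_b$. Then \eqref{it:coefficient} holds. Since $c(\eta)\neq0$ for large $N$, so does \eqref{it:nonvertical}.

To prove \eqref{it:oscillate}, we consider the coefficients of $b^2e^{2i\sigma}$ in $\langle\varrho_b^{-1}\rangle$ and in $\langle\varrho_b\rangle\langle\varrho_b^{-1}\rangle$. By \eqref{eq:close}, they can be computed from the approximate solution. Its terms up to order $b^2$ have degree at most $2<N$, so averages over $y$ may be replaced by averages over $(\psi,x)$. The two coefficients are therefore continuous functions of $\eta$. At $\eta=0$ we have $\varrho=a$, and by \eqref{eq:averages} they equal $(8+i\sqrt2)/24$ and $1/8$. Hence they are nonzero for large $N$, and \eqref{it:oscillate} holds for small $b\neq0$.
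\end{proof}

\subsection{Closing the curves}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $N$ as in Proposition~\ref{prop:branch}, so large that $|e^{-2\pi/\omega_b}-e^{-\sqrt2\pi}|<\eps_0$ for all small $b$. The function
\[
 b\mapsto\nu=\frac{J_b}{NJ_b-1}
\]
is analytic and not constant. Its values for small $b>0$ therefore contain an open interval $I\subset(0,\infty)$.

By inclusion--exclusion, the number of integers $p\in qI$ coprime to $q$ is $\phi(q)|I|+O(2^{k(q)})$, where $\phi$ is Euler's function and $k(q)$ counts the prime factors of $q$. This number tends to infinity as $q\to\infty$. For large $q$, take any such $p$, and choose a small $b>0$ with $\nu=p/q$.

The function $h(\theta,\tau):=h_b(\nu\theta,\omega_b\tau)$ is a smooth solution to \eqref{eq:rescaled} that is $2\pi q/p$-periodic in $\theta$. After reparametrization, the curves $e^{-\tau}\gamma_{h(\cdot,\tau)}$ form a solution $\gamma$ to \eqref{eq:SDF} on $(-\infty,0)$. They are closed and locally convex, with rotation number $q$. Periodicity in $\tau$ gives \eqref{it:dss} with $\Lambda=e^{-2\pi/\omega_b}$. Property \eqref{it:nonconst} follows from \eqref{eq:LB} and Proposition~\ref{prop:branch}\,\eqref{it:oscillate}.

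Since $p\geq2$ for large $q$, the curves are invariant under a nontrivial rotation about the origin. Hence the origin is their center of mass.

By Proposition~\ref{prop:branch}\,\eqref{it:coefficient}, the smallest period of $h$ in $\theta$ is exactly $2\pi q/p$. In particular, different values of $p$ give inequivalent solutions. Finally, suppose that some $\gamma(t)$ is a multiple cover. By uniqueness and \eqref{it:dss}, the function $h$ then has a period $2\pi q'$ for a proper divisor $q'$ of $q$. This forces $pq'/q\in\Z$, which is impossible. Thus \eqref{it:shape} holds.
\end{proof}

\begin{proof}[Proof of Remark~\ref{rem:mu}]
The additional term adds $\frac\mu2\varrho^{-2}$ to $\mathcal F_N$. Keep $N$ fixed. The derivatives used to construct $h_*$ and to solve \eqref{eq:exact} are invertible, so both $h_*$ and the branch continue analytically to small $\mu$. Choose a compact interval of small $b>0$. For small $|\mu|$, the values of $\nu$ on it still cover a fixed open interval, and Proposition~\ref{prop:branch}\,\eqref{it:oscillate} persists on it by continuity. The rest of the proof is unchanged.
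\end{proof}

\section{Closed hypersurfaces}\label{sec:hyper}

We use a standard consequence of Floquet theory and Schauder estimates; see \cite[Chapter~7]{Henry} and \cite[Chapter~6]{Lunardi}. Let $A(\tau)$ be a fourth-order operator on a circle, with smooth coefficients of period $\tau_*$ in $\tau$, such that $\partial_\tau-A(\tau)$ is uniformly parabolic. Its period map is compact. If this map has no eigenvalue of modulus $e^{-c\tau_*}$, then $\partial_\tau-A(\tau)$ is an isomorphism
\begin{equation}\label{eq:floquet}
 e^{-c\tau}C^{4+\alpha,1+\alpha/4}(S^1\times\R)\to e^{-c\tau}C^{\alpha,\alpha/4}(S^1\times\R).
\end{equation}
By compactness, this condition holds for all but finitely many $c\in(0,1)$.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $\bar h(\theta,\tau)$ be the solution to \eqref{eq:rescaled} that defines $\gamma$. We regard it as a function on $(\R/2\pi q\Z)\times\R$, of period $\tau_*$ in $\tau$. Put $R:=e^{-\tau}$, and consider the hypersurfaces
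\[
 \big\{(r\vartheta,z)\in\R^m\times\R\ \big|\ \vartheta\in S^{m-1},\ (r,z)=(1,0)+R\gamma_h(\theta)\big\}.
\]
Here $r=1+R(h\cos\theta-h_\theta\sin\theta)$, and the mean curvature is $(R\varrho)^{-1}+(m-1)r^{-1}\cos\theta$. Hence they move by surface diffusion if
\begin{equation}\label{eq:revolution}
 2\eps(h_\tau-h)=\frac1{\varrho\,r^{m-1}}\,\partial_\theta\bigg(\frac{r^{m-1}}\varrho\,\partial_\theta\Big(\frac1\varrho+(m-1)\frac{R\cos\theta}r\Big)\bigg).
\end{equation}
For $R=0$ this is \eqref{eq:rescaled}. Writing $h=\bar h+u$, we thus obtain
\[
 u_\tau-A(\tau)u=Q(u)+R\,\mathcal E(u,R),
\]
where $A$ is as above. For small $u$ and $R$, the terms $Q$ and $\mathcal E$ are smooth functions of $\theta,\tau,R,u,\dots,\partial_\theta^4u$, periodic in $\tau$, and $Q$ vanishes to second order at $u=0$.

Fix $c\in(0,1)$ such that \eqref{eq:floquet} is an isomorphism. Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and let $\tau_0$ be a large multiple of $\tau_*$. We solve
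\[
 u_\tau-A(\tau)u=\chi(\tau-\tau_0)\big(Q(u)+R\,\mathcal E(u,R)\big)
\]
on the whole cylinder, measuring functions by the H\"older norms of their products with $e^{c(\tau-\tau_0)}$. By periodicity, the norm of the inverse of $\partial_\tau-A$ is independent of $\tau_0$. The weight is at least $1$ on the support of the right hand side. Hence, for small $u$, the right hand side has norm at most $C(\|u\|^2+e^{-\tau_0})$, and Lipschitz constant at most $C(\|u\|+e^{-\tau_0})$. For large $\tau_0$, the contraction principle gives a solution with $\|u\|\leq Ce^{-\tau_0}$.

Then $h=\bar h+u$ solves \eqref{eq:revolution} for $\tau\geq\tau_0+1$, with $\varrho>0$ and $r>0$. By parabolic regularity, $h-\bar h\to0$ smoothly as $\tau\to\infty$. The hypersurfaces therefore collapse to $S^{m-1}\times\{0\}$, with curvature at most $C/R$.

Under parabolic rescaling at a point of this sphere, the factor $S^{m-1}$ converges to $\R^{m-1}$. The profile curves converge, along subsequences, to parabolic rescalings of $\gamma$. By Theorem~\ref{thm:main}\,\eqref{it:dss}, each such rescaling occurs. None of the limit flows is a soliton, since $LB$ is not constant on their cross sections.
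\end{proof}

\appendix

\section{The direction of the bifurcation}\label{sec:app}

We consider the solution of Proposition~\ref{prop:formal} at $\eta=0$. All equations below hold up to $O(b^4)$.

\subsection{A scalar equation}

Put $u:=a^{-2}$ and $W=\sqrt w\,e^{i\phi}$. The function $\phi$ is periodic, since $W$ is close to $1$. The equations $G_1=0$ and $G_0=0$ become
\[
 Z-iJZ_x=u^{-2}W,\qquad w=u+\tfrac12\dot u.
\]
Apply $1-\partial_\tau$ to the first equation and divide by $W$. Taking real and imaginary parts gives $X=1+J\phi_x$ and $\dot\phi=JY$, where
\[
 X:=u^{-2}\Big(1+\frac{2\dot u}u-\frac{\dot w}{2w}\Big),\qquad Y:=\frac{u^2w_x}{2w}.
\]
Hence, with $\langle\cdot\rangle$ now denoting the average over $x$,
\begin{equation}\label{eq:scalar}
 \dot X=J^2Y_x,\qquad \langle X\rangle=1.
\end{equation}

Write $u=1+v$ and $r:=v+\frac12\dot v$. The homogeneous parts of $X-1$ and $Y$ of degrees one to three are
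\begin{align*}
 X_1&=-\tfrac14(\ddot v-6\dot v+8v), & Y_1&=\tfrac12r_x,\\
 X_2&=3(1-\partial_\tau)v^2+\tfrac12\dot r(2v+r), & Y_2&=\tfrac12r_x(v-\tfrac12\dot v),\\
 X_3&=-4(1-\partial_\tau)v^3-\tfrac12\dot r(3v^2+2vr+r^2), & Y_3&=\tfrac18r_x\dot v^2.
\end{align*}
On $e^{\lambda\tau}\cos x$, the linear part $\dot X_1-J^2\partial_xY_1$ acts as multiplication by $-\frac14P(\lambda,J)$.

From now on let $\lambda:=i\sqrt2$, so that $\lambda^2=-2$. Put $E:=e^{i\sigma}$ and $f:=E+\overline E$. By our normalization,
\[
 v=bf\cos x+b^2(\varphi+\chi\cos2x)+O(b^3),
\]
where $\varphi=\varphi_0+\varphi_2E^2+\overline{\varphi_2E^2}$, and $\chi$ has the same form. Since $(\omega,J)=(\sqrt2,\sqrt6)+O(b^2)$, we may use $\dot E=\lambda E$ and $J^2=6$ in the nonlinear terms and at order $b^2$.

\subsection{Second order}

On $f\cos x$ we have $X_2=A\cos^2x$ and $Y_2=-K\sin x\cos x$, where
\begin{align*}
 A&=\tfrac32f^2-\tfrac{19}4f\dot f+\tfrac14\dot f^2=4+2\Re\big[(1-\tfrac{19}4\lambda)E^2\big],\\
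 K&=\tfrac12f^2-\tfrac18\dot f^2=\tfrac12+2\Re\big[\tfrac34E^2\big].
\end{align*}
At order $b^2$, equation \eqref{eq:scalar} reads
\[
 \ddot\varphi-6\dot\varphi+8\varphi=2A,\qquad
 \dddot\chi-6\ddot\chi-16\dot\chi-48\chi=2\dot A+24K.
\]
The two operators on the left multiply $E^2$ by $-12\lambda$ and $-48\lambda$, respectively. Therefore
\[
 \varphi_0=1,\qquad \varphi_2=\frac{19+2\lambda}{24},\qquad
 \chi_0=-\frac14,\qquad \chi_2=\frac{-1+7\lambda}{12}.
\]
Since $a^{-1}=(1+v)^{1/2}$, we also obtain
\begin{equation}\label{eq:averages}
 \begin{aligned}
 \langle a^{-1}\rangle&=1+b^2\big(\tfrac12\varphi-\tfrac1{16}f^2\big)+O(b^3),\\
 \langle a\rangle\langle a^{-1}\rangle&=1+\tfrac18b^2f^2+O(b^3).
 \end{aligned}
\end{equation}
The coefficients of $b^2E^2$ here are $(8+\lambda)/24$ and $1/8$.

\subsection{Third order}

The coefficients of $E$ in $f^3$, $f^2\dot f$, $f\dot f^2$, $\dot f^3$ are $3$, $\lambda$, $2$, $6\lambda$, respectively.

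We first compute the coefficient of $b^3E\cos x$ in $X_2+X_3$. In $X_2$, the cross term of $E$ and $1$ is $\frac92(1-\lambda)E$, and the cross term of $\overline E$ and $E^2$ is $(\frac12-4\lambda)E$. Thus $X_2$ contributes
\[
 \tfrac92(1-\lambda)\big(\varphi_0+\tfrac12\chi_0\big)+\big(\tfrac12-4\lambda\big)\big(\varphi_2+\tfrac12\chi_2\big)=\frac{117-108\lambda}{16}.
\]
On $f\cos x$ we have
\[
 X_3=\big[-4(1-\partial_\tau)f^3+3f^3-2f^2\dot f-\tfrac78f\dot f^2-\tfrac18\dot f^3\big]\cos^3x,
\]
which contributes $(-57+111\lambda)/16$. The total is $(60+3\lambda)/16$.

Next we compute the coefficient of $b^3E\sin x$ in $Y_2+Y_3$. With $\tilde\varphi:=\varphi-\frac12\chi$, the coefficient of $b^3\sin x$ in $Y_2$ is
\[
 -\tfrac12\big[(\chi+\tfrac12\dot\chi)(f-\tfrac12\dot f)+(f+\tfrac12\dot f)(\tilde\varphi-\tfrac12\dot{\tilde\varphi})\big].
\]
The coefficients of $E$ in the two products are $-2$ and $\frac12-\frac{11}{16}\lambda$, so $Y_2$ contributes $(24+11\lambda)/32$. On $f\cos x$ we have
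\[
 Y_3=-\tfrac18(f+\tfrac12\dot f)\dot f^2\sin x\cos^2x,
\]
which contributes $-(2+3\lambda)/32$. The total is $(11+4\lambda)/16$.

The coefficient of $E\cos x$ in \eqref{eq:scalar} now gives
\[
 \tfrac14P(i\omega,J)=\Big(\lambda\,\frac{60+3\lambda}{16}-6\,\frac{11+4\lambda}{16}\Big)b^2+O(b^3)=\tfrac94(\lambda-2)b^2+O(b^3).
\]
By \eqref{eq:Pimag}, this means
\[
 6\omega^2-2J^2=-18b^2+O(b^3),\qquad 8-\omega^2-J^2=9b^2+O(b^3).
\]
We conclude that
\[
 J^2=6-\tfrac92b^2+O(b^3),\qquad \omega^2=2-\tfrac92b^2+O(b^3).
\]
Hence $c(0)=-9/2$, which completes the proof of Proposition~\ref{prop:formal}.

\end{document}
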